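\documentclass[12pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\unorm}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Words}{\mathcal{W}}
\newcommand{\Out}{\operatorname{Out}}

\begin{document}

\title{Spectral Low Rank Approximation in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be a real matrix with $n$ rows and $d\le n$ columns, and let $N=nd$. For fixed $k$ and $\eps$, we compute in $O(N)$ time a matrix of rank at most $k$ whose distance from $A$ is within a factor $1+\eps$ of the optimum in the spectral norm, and in fact in all unitarily invariant norms at once. For the spectral norm and arbitrary parameters, the running time is
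$O\bigl(N(\log k+\eps^{-1/2}\log(1/\eps))\bigr)+n(k/\eps)^{O(1)}$.
The leading term for block Krylov iteration is $Nk\eps^{-1/2}\log d$.

The algorithm is randomized. As far as we know, linear time had not been achieved even for estimating the largest singular value of a square matrix up to a constant factor.
\end{abstract}

\section{Introduction}

Let $A$ be a real $n\times d$ matrix, $n\ge d$, with singular values $\sigma_1\ge\dots\ge\sigma_d$. Truncating its singular value decomposition (SVD) gives a matrix $A_k$ that is a best rank $k$ approximation to $A$ in every unitarily invariant norm \cite{Mir60}. The SVD takes $O(nd^2)$ time, while the input has size $N=nd$. We ask how much of this guarantee can be obtained in \emph{linear} time $O(N)$, if an extra factor of $1+\eps$ in the error is allowed.

The central case is the spectral norm, where one wants a matrix $B$ of rank at most $k$ with
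\[
   \norm{A-B}_2\le(1+\eps)\,\sigma_{k+1}.
\]
The corresponding guarantee for the Frobenius norm can be empty on noisy data. If $\sigma_1=10$, the other singular values equal $1$, and $d$ is large, then the zero matrix is a nearly optimal rank one approximation in the Frobenius norm. In the spectral norm, one has to find the signal.

\paragraph{Previous work.}
For fixed $k$ and $\eps$, the power and Lanczos methods take $O(N\log d)$ time; see Kuczy\'nski and Wo\'zniakowski \cite{KW92} for $k=1$. Har-Peled \cite{Har06} identified this logarithm as the obstacle to linear time, and removed it for the Frobenius norm. Deshpande and Vempala \cite{DV06} and Sarl\'os \cite{Sar06} obtained such algorithms at about the same time. Clarkson and Woodruff \cite{CW13} later reached time $O(\nnz(A))+n(k/\eps)^{O(1)}$, where $\nnz(A)$ is the number of nonzero entries. Woodruff \cite{Woo14} asked whether the same running time is possible for the spectral norm.

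For that norm the logarithm has remained, even for dense square matrices, $k=1$ and constant $\eps$. The block Krylov method of Musco and Musco \cite{MM15} has leading cost $O(\nnz(A)\,k\eps^{-1/2}\log d)$. If $A$ is dense and $k$ is at most a small power of $d$, rectangular matrix multiplication \cite{Cop82} replaces the factor $k$ by further logarithms; see Kacham and Woodruff \cite{KW24} for this approach. Methods that run in $O(N\log k)$ time lose a factor polynomial in the dimension in the error \cite{WLRT08,HMT11}. The recent sketched power method of Chenakkod and Derezi\'nski \cite{CD26} runs in near-linear time without fast matrix multiplication, and loses a factor $\sqrt{k+1}$.

There was good reason to expect the logarithm to stay. Simchowitz \textit{et al.}\ \cite{SER18} proved that it is necessary for finding leading eigenvectors by matrix-vector products. Bakshi and Narayanan \cite{BN23} proved that spectral rank one approximation needs $\Omega(\eps^{-1/2}\log d)$ such products when $d$ is large. See also \cite{ZWZ26} for general $k$.

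\paragraph{Our Results.}
We show that spectral low rank approximation can be done in linear time. For any real matrix, our algorithm returns a $(1+\eps)$-approximation with constant probability, in time
\[
   O\Bigl(N\Bigl(\log k+\frac{\log(1/\eps)}{\sqrt\eps}\Bigr)\Bigr)+n\,(k/\eps)^{O(1)};
\]
see Theorem~\ref{thm:main}. It also estimates each of $\sigma_1,\dots,\sigma_k$ up to an additive $\eps\sigma_{k+1}$. For fixed $\eps$, the factor $k\log d$ of block Krylov iteration thus becomes $\log k$. With leading cost $O(N(k/\eps)\log(k/\eps))$, a single output is a $(1+\eps)$-approximation in \emph{every} unitarily invariant norm (Corollary~\ref{cor:all}). For a matrix with $s$ nonzero entries, and fixed $k$ and $\eps$, the expected time is $O(s\log(2N/s))+n\log^{O(1)}n$ (Theorem~\ref{thm:sparse}).

This answers Woodruff's question for dense matrices and fixed $\eps$, up to the factor $\log k$. The question remains open for general sparse matrices and for $\eps$ tending to zero.

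The algorithm still performs $\Theta(\eps^{-1/2}\log d)$ Krylov iterations, but makes each of them cheaper than reading the matrix. It first subtracts from $A$ a crude Frobenius approximation, leaving a residual of Frobenius norm $O(\sqrt d\,\sigma_{k+1})$. Now $\sqrt d$ is exactly the factor by which random noise is smaller in the spectral norm than in the Frobenius norm. Hence we may round the residual randomly to $O(\log(1/\eps))$ bits per entry on average, whatever the entries of $A$ and its condition number, and change it by only $\eps\sigma_{k+1}$. A matrix with so short a description can be applied to a real vector in $O(N\log(1/\eps)/\log d)$ operations, by sharing partial sums between rows. The two logarithms cancel. To treat $k$ vectors at once, we pass the rounded matrix through a bilinear scheme for thin matrix products, and show that this barely lengthens its description. The matrix-vector lower bounds do not apply, because rounding requires the individual entries.

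Several of the ingredients are known. Random rounding for low rank approximation is due to Achlioptas and McSherry \cite{AM07}, whose error is additive and depends on the largest entry. Sharing partial sums goes back to Lupanov \cite{Lup56}, Arlazarov \textit{et al.}\ \cite{ADKF70} and Pippenger \cite{Pip80}; it was applied to numerical matrix-vector products in \cite{LZ09,MGB21}. The bilinear scheme comes from Sch\"onhage \cite{Sch81} and Coppersmith \cite{Cop82}, and we use it in the form given by Alman and Vassilevska Williams \cite{AV26}. Our contribution is the compression of an arbitrary real matrix with error relative to $\sigma_{k+1}$ (Lemma~\ref{lem:compress}), its sparse counterpart, and the resulting algorithms.

\section{Preliminaries}

\subsection{Notations}

Throughout, $n\ge d>k\ge1$, $N=nd$ and $0<\eps\le1/2$. Logarithms are binary, and $[t]=\{1,\dots,t\}$. We write $\sigma_i(M)$ for the singular values of a matrix $M$, extended by zeros, and put $\sigma=\sigma_{k+1}(A)$. Also, $\ip{M}{M'}=\tr(M^TM')$ and $\norm{M}_1=\sum_{i,j}|M_{ij}|$. A unitarily invariant norm is denoted by $\unorm{\cdot}$. Such a norm is obtained by applying to the vector of singular values a norm that is invariant under permutations and sign changes.

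We work in the real RAM, as in \cite{Har06,MM15}. Arithmetic operations, square roots, comparisons, and drawing a Gaussian or uniform number take unit time. Addresses are integers of $O(\log N)$ bits. As is customary, the SVD of an $a\times b$ matrix is charged $O(ab\min(a,b))$ time. We do not use a floor function, and we never pack several numbers into one register in order to do arithmetic on them in parallel.

\subsection{Krylov iteration on a nearby matrix}

A matrix $Z$ with orthonormal columns $z_1,\dots,z_k\in\R^n$ is \emph{$\eps$-good} for $M\in\R^{n\times d}$ if
\[
  \norm{M-ZZ^TM}_2\le(1+\eps)\sigma_{k+1}(M)
  \quad\text{and}\quad
  \bigl|\norm{M^Tz_i}^2-\sigma_i(M)^2\bigr|\le\eps\,\sigma_{k+1}(M)^2
  \quad\text{for } i\in[k].
\]
A \emph{block product} with $M$ is a product $MY$ or $M^TX$, where $X$ and $Y$ have at most $k$ columns.

\begin{theorem}[Musco and Musco \cite{MM15}]\label{thm:krylov}
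Block Krylov iteration returns, with probability at least $0.98$, a matrix that is $\eps$-good for $M$. It accesses $M$ only through $t=O(\eps^{-1/2}\log d)$ block products, and takes $O(n(kt)^2+(kt)^3)$ additional time.
\end{theorem}

We will run this method on a perturbation of $A$. The next lemma transfers the guarantee back to $A$, and extends it to all norms. The use of an additive Frobenius bound to control other norms is in the spirit of Gu \cite{Gu15}.

\begin{lemma}\label{lem:perturb}
Suppose that $\norm{\tA-A}_2\le\eps\sigma$ and that $Z$ is $\eps$-good for $\tA$. Let $P=ZZ^T$. Then:
\begin{itemize}
\item[(i)] $\norm{A-PA}_2\le(1+4\eps)\sigma$.
\item[(ii)] $\bigl|\norm{A^Tz_i}-\sigma_i(A)\bigr|\le4\eps\sigma$ for $i\in[k]$.
\item[(iii)] $\unorm{A-PA}\le(1+8k\sqrt\eps)\,\unorm{A-A_k}$ for every unitarily invariant norm.
\end{itemize}
\end{lemma}

\begin{proof}
Let $E=\tA-A$ and $\tilde\sigma=\sigma_{k+1}(\tA)$. By Weyl's inequality, corresponding singular values of $A$ and $\tA$ differ by at most $\eps\sigma$. In particular, $\tilde\sigma\le(1+\eps)\sigma\le2\sigma$.

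(i) We have $\norm{(I-P)A}_2\le(1+\eps)\tilde\sigma+\eps\sigma\le(1+4\eps)\sigma$.

(ii) As $\sigma_i(\tA)\ge\tilde\sigma$, goodness gives $\bigl|\norm{\tA^Tz_i}-\sigma_i(\tA)\bigr|\le\eps\tilde\sigma\le2\eps\sigma$. Replacing $\tA$ by $A$ changes each of the two terms by at most $\eps\sigma$.

(iii) Let $P_*$ be the projection onto the top $k$ left singular vectors of $A$, and let $D=P_*-P$. Then $D$ has rank at most $2k$, and $\norm{D}_2\le1$. Moreover, $DA=(I-P)A-(I-P_*)A$, so $\norm{DA}_2\le6\sigma$ by (i). By goodness,
\[
  \tr(\tA^TD\tA)=\norm{P_*\tA}_F^2-\norm{P\tA}_F^2
  \le\sum_{i\le k}\bigl(\sigma_i(\tA)^2-\norm{\tA^Tz_i}^2\bigr)\le4k\eps\sigma^2 .
\]
The absolute value of the trace of a matrix is at most its rank times its spectral norm. Therefore
\begin{align*}
  \Delta:=\norm{A-PA}_F^2-\norm{A-A_k}_F^2
  &=\tr(A^TDA)=\tr(\tA^TD\tA)-2\tr(E^TDA)-\tr(E^TDE)\\
  &\le(4+24+2)k\eps\sigma^2=30k\eps\sigma^2 .
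\end{align*}
Let $a_i=\sigma_i(A-PA)$ and $b_i=\sigma_i(A-A_k)=\sigma_{i+k}(A)$. Since $PA$ has rank at most $k$ and $I-P$ is a contraction, $b_i\le a_i\le\sigma_i(A)$. Thus, for $x>0$, the function
$\nu(x)=|\{i:a_i>x\}|-|\{i:b_i>x\}|$
takes values in $[0,k]$. It satisfies $\int_0^\infty2x\,\nu(x)\,dx=\Delta$. For any $\theta>0$ we get
\[
   \sum_i(a_i-b_i)=\int_0^\infty\nu(x)\,dx\le k\theta+\frac{\Delta}{2\theta}.
\]
Optimizing over $\theta$ gives $\norm{a-b}_1\le\sqrt{2k\Delta}\le8k\sqrt\eps\,\sigma$. Let $g$ be the vector norm that induces $\unorm{\cdot}$, scaled so that $g(1,0,\dots,0)=1$. Then $g(a)\le g(b)+\norm{a-b}_1$ and $g(b)\ge b_1=\sigma$, which proves the claim.
\end{proof}

\subsection{Rounding the residual}

Assume that $2k+3\le d$. Let $\Omega$ be a $d\times(2k+3)$ standard Gaussian matrix, and let the columns of $U$ be an orthonormal basis for the column space of $A\Omega$. Define
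\begin{equation}\label{eq:residual}
   V=A^TU,\qquad R=A-UV^T,\qquad \eta=\frac{\eps\norm{R}_F}{600\sqrt N}.
\end{equation}
We call $R$ the \emph{residual}. The number $\eta$ will be the width of the rounding grid.

\begin{lemma}\label{lem:residual}
With probability at least $0.99$, we have $4\eta\sqrt n\le\eps\sigma$.
\end{lemma}

\begin{proof}
Halko \textit{et al.}\ \cite[Theorem 10.5]{HMT11} show that if $\Omega$ has $j+p\le d$ columns, where $j,p\ge2$, then
$\mathbf{E}\norm{R}_F\le(1+j/(p-1))^{1/2}\norm{A-A_j}_F$.
For $j=k+1$ and $p=k+2$, this is at most $\sqrt{2d}\,\sigma$. By Markov's inequality, $\norm{R}_F\le150\sqrt d\,\sigma$ with probability at least $0.99$. Finally, $4\eta\sqrt n=\eps\norm{R}_F/(150\sqrt d)$.
\end{proof}

\begin{lemma}\label{lem:round}
Let $S\in\R^{n\times d}$ be given by a list of at most $s$ entries, the others being zero, where $1\le s\le N$. Let $\eta>0$ and $\Lambda=2+\norm{S}_F/(\eta\sqrt s)$. In $O(s\log\Lambda)$ time one can compute an integer matrix $T$ that vanishes wherever $S$ does, and has $\norm{T}_1\le\Lambda s$. With probability at least $0.99$, it satisfies $\norm{S-\eta T}_2\le4\eta\sqrt n$.
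\end{lemma}

\begin{proof}
Round each $S_{ij}/\eta$ up or down to an integer $T_{ij}$, independently, with the probabilities that make $\mathbf{E}T_{ij}=S_{ij}/\eta$. By Cauchy--Schwarz, $\norm{S}_1\le\sqrt s\norm{S}_F$, which gives the bound on $\norm{T}_1$. The neighboring integers are found by doubling and binary search in $O(\log(2+|S_{ij}|/\eta))$ steps. By concavity of the logarithm, these costs add up to $O(s\log\Lambda)$.

The entries of $E=S-\eta T$ are independent, have mean zero, and each ranges over an interval of length $\eta$. For fixed unit vectors $x$ and $y$, Hoeffding's inequality gives $\Pr[x^TEy>2\eta\sqrt n]\le e^{-8n}$. Take $1/4$-nets of the two unit spheres, of sizes at most $9^n$ and $9^d$. Then $\norm{E}_2$ is at most twice the maximum of $x^TEy$ over the nets. The probability of failure is at most $81^ne^{-8n}<0.01$, as $n\ge2$.
\end{proof}

\subsection{Multiplying by a matrix with a short description}

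The following is the method of \cite{Lup56,ADKF70,LZ09}, with a variable length code to accommodate large entries and sparse rows.

\begin{lemma}\label{lem:tables}
Let $C$ be an $a\times b$ integer matrix with at most $s$ nonzero entries, $1\le s\le ab$, listed row by row from left to right. Let
\[
   W=s\log\frac{2ab}{s}+\sum_{C_{ij}\ne0}\log(2+|C_{ij}|),
\]
and let $h\ge1$ be an integer. After $O(W+a+b2^h)$ preprocessing time, the products $Cy$ and $C^Tx$ can be computed exactly, for any real vectors $x$ and $y$, in $O(W/h+a+b2^h)$ time.
\end{lemma}

\begin{proof}
The \emph{gap} of a nonzero entry is its distance from the preceding nonzero entry of its row, or its column index if there is none. Describe the entry by a \emph{token}, consisting of its gap, its absolute value and its sign. We write a positive integer $z$ as $\lfloor\log z\rfloor$ zeros followed by its binary expansion. This code is prefix-free, so a string of tokens can be parsed in only one way. The gaps add up to at most $ab$, and $z\log(4ab/z)$ is increasing for $0<z\le ab$. By concavity, the sum of $\log(2\cdot\text{gap})$ over all tokens is at most $s\log(4ab/s)$. Hence the tokens have $O(W)$ bits in total, and they can be generated in $O(W+a)$ time.

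Cut each row greedily into \emph{runs} of consecutive tokens, with at most $h$ bits in a run. A token of more than $h$ bits forms a \emph{long} run by itself; the other runs are \emph{short}. Two consecutive runs of a row have more than $h$ bits together, so there are $O(W/h+a)$ runs.

A nonempty initial segment of a short run is determined by its bit string and by the column of the nonzero entry that precedes the run (zero, if there is none). Thus, over all rows, there are at most $b2^{h+1}$ distinct such segments. Scan the rows and create a node for each distinct segment, detecting repetitions with an array indexed by the column and the bit string. A node stores the column $j$ and the value $c$ of its last entry. Its parent, if it has one, is the segment with that entry removed. This completes the preprocessing.

To compute $Cy$, visit the nodes in order of creation. Give each node the value $cy_j$ plus the value of its parent, if any. Each coordinate of $Cy$ is now a sum with one term for each run of that row, a long run being evaluated directly. To compute $C^Tx$, first add $x_i$ to a counter at the node of each short run of row $i$, for all $i$. Then visit the nodes in reverse order. A node with counter $z$ adds $cz$ to output coordinate $j$, and adds $z$ to the counter of its parent. Long runs are again handled directly. Both procedures spend constant time on each run, node, row and column.
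\end{proof}

\begin{remark}\label{rem:easy}
We already have linear time for fixed $k$ and $\eps$. Compute \eqref{eq:residual} in $O(Nk)$ time, and apply Lemma~\ref{lem:round} to $R$ with $s=N$. Then $\tA=UV^T+\eta T$ is within $\eps\sigma$ of $A$ with probability at least $0.98$. Here $\Lambda=2+600/\eps$, so by concavity $T$ has $W=O(N\log(1/\eps))$. Taking $h=\lceil\frac12\log d\rceil$, we can multiply $\tA$ or $\tA^T$ by a vector in $O(N\log(1/\eps)/\log d+nk)$ time. Theorem~\ref{thm:krylov} then yields the guarantees of Lemma~\ref{lem:perturb} in time
\[
   O\bigl(Nk\eps^{-1/2}\log(1/\eps)\bigr)+n(k\eps^{-1}\log d)^{O(1)} .
\]
The next tool serves to remove the factor $k$.
\end{remark}

\subsection{A scheme for thin products}

The construction below is that of Alman and Vassilevska Williams \cite{AV26}, which builds on \cite{Sch81,Cop82}. We give it in full because we need the additional property (iii), which says that the scheme nearly preserves description length.

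\begin{lemma}\label{lem:scheme}
Let $r=4^m$ with $m\ge1$. In $r^{O(1)}$ time one can construct an integer $K\le r^{16}$, a set $\Words$ of at most $8K^2$ indices, and matrices $\Phi_\tau,\Psi_\tau\in\mathbb{Z}^{K\times r}$ and $\Xi_\tau\in\{0,1\}^{K\times K}$ for $\tau\in\Words$, with the following properties.
\begin{itemize}
\item[(i)] $XY^T=\sum_{\tau}\ip{\Phi_\tau}{X}\ip{\Psi_\tau}{Y}\,\Xi_\tau$ for all $X,Y\in\R^{K\times r}$.
\item[(ii)] The map $T\mapsto(\ip{\Xi_\tau}{T})_\tau$, and its adjoint $(c_\tau)_\tau\mapsto\sum_\tau c_\tau\Xi_\tau$, can be evaluated in $O(mK^2)$ time.
\item[(iii)] For all $T\in\R^{K\times K}$ and $\Lambda\ge1$,
\[
   \sum_\tau\log\bigl(2+|\ip{\Xi_\tau}{T}|\bigr)=O\bigl(K^2\log(2m\Lambda)+\norm{T}_1/\Lambda\bigr).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We start with Sch\"onhage's identity. Take one copy of $\R^7$ with \emph{outer} coordinates $x_1,x_2,x_3$ and \emph{inner} coordinates $p_{ij}$, for $i,j\in[2]$. Take a second copy with outer coordinates $y_1,y_2,y_3$ and inner coordinates $q_{ij}$. Extend $p$ and $q$ to $3\times3$ arrays of linear forms by
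\[
  p_{i3}=0,\qquad p_{3j}=-p_{1j}-p_{2j},\qquad q_{3j}=0,\qquad q_{i3}=-q_{i1}-q_{i2}.
\]
The columns of $p$ and the rows of $q$ sum to zero. For the ten letters of the alphabet $\Gamma=[3]^2\cup\{*\}$, define
\[
  \phi_{ij}=x_i+p_{ij},\quad \psi_{ij}=y_j+q_{ij},\quad
  \phi_*=-(x_1+x_2+x_3),\quad \psi_*=y_1+y_2+y_3 .
\]
Expanding the products gives
\begin{equation}\label{eq:identity}
   \sum_{\gamma\in\Gamma}\phi_\gamma\psi_\gamma=\sum_{i,j\in[2]}p_{ij}q_{ij}.
\end{equation}

Let $\ell=19m$, $K_0=\lfloor\binom{\ell}{m}^{1/2}\rfloor$ and $K=K_03^{\ell-m}$. The number of words in $\Gamma^\ell$ with exactly $t$ stars is $M_t=\binom{\ell}{t}9^{\ell-t}$. We have $K^2\le M_m\le4K^2$, and so $K\le10^{\ell/2}\le r^{16}$. Let $\Words$ be the set of words with at most $m$ stars. A word with $m-e$ stars has \emph{order} $e$. For $1\le t\le m$ we have $M_{t-1}/M_t=9t/(\ell-t+1)<1/2$. Hence there are at most $4K^22^{-e}$ words of order $e$, and $|\Words|\le8K^2$. Write $\tau\preceq w$ if $\tau$ agrees with $w$ in all positions where $w$ has no star.

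(i) Choose distinct $m$-element sets $Q(\alpha,\beta)\subseteq[\ell]$, for $\alpha,\beta\in[K_0]$. Index the rows of $X$ and $Y$ by $[K_0]\times[3]^{\ell-m}$, and their columns by $([2]^2)^m$. We define tensors $\hat X,\hat Y\in(\R^7)^{\otimes\ell}$, whose entries are indexed by strings of $\ell$ coordinates. Consider the string whose inner positions are exactly $Q(\alpha,\beta)$, whose inner subscripts spell $\mathbf c$, and whose outer subscripts spell $\mathbf i$. At this string, $\hat X$ has the entry $X_{(\alpha,\mathbf i),\mathbf c}$ and $\hat Y$ has the entry $Y_{(\beta,\mathbf i),\mathbf c}$. All other entries are zero. Define $\Phi_\tau$ and $\Psi_\tau$ by
\[
  \ip{\Phi_\tau}{X}=(\phi_{\tau_1}\otimes\dots\otimes\phi_{\tau_\ell})(\hat X),\qquad
  \ip{\Psi_\tau}{Y}=(\psi_{\tau_1}\otimes\dots\otimes\psi_{\tau_\ell})(\hat Y).
\]
To the entry $((\alpha,\mathbf i),(\beta,\mathbf j))$ of a $K\times K$ matrix, assign the word $w$ that has stars on $Q=Q(\alpha,\beta)$, and the letters $(i_1,j_1),\dots,(i_{\ell-m},j_{\ell-m})$ elsewhere. Different entries get different words. Let $\Xi_\tau$ have a $1$ at this entry exactly when $\tau\preceq w$.

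At this entry, the right side of (i) is $\sum_{\tau\preceq w}\ip{\Phi_\tau}{X}\ip{\Psi_\tau}{Y}$. This is a tensor product of $\ell$ bilinear forms, evaluated at $(\hat X,\hat Y)$. At the positions in $Q$ the form is \eqref{eq:identity}, which involves only inner coordinates on both sides. The tensors $\hat X$ and $\hat Y$ are supported on strings with exactly $m=|Q|$ inner positions. So, at each position outside $Q$, only the term $x_iy_j$ of $\phi_{ij}\psi_{ij}$ contributes. The sum is therefore $\sum_{\mathbf c}X_{(\alpha,\mathbf i),\mathbf c}Y_{(\beta,\mathbf j),\mathbf c}$, as required.

(ii) This is Yates's algorithm. Keep an array $f$ indexed by $\Words$, which initially holds each entry of $T$ at its word, and zeros elsewhere. For $t=1,\dots,\ell$, and for each $\tau$ with $\tau_t\ne*$ and fewer than $m$ stars, add $f(\tau')$ to $f(\tau)$, where $\tau'$ is $\tau$ with a star put in position $t$. By induction, after round $t$ the value $f(\tau)$ is the sum of the initial values over all $w\succeq\tau$ in $\Words$ that agree with $\tau$ beyond position $t$. So at the end $f(\tau)=\ip{\Xi_\tau}{T}$. The list of these at most $\ell|\Words|$ additions is prepared in advance. For the adjoint, go through the list backwards, exchanging the roles of $\tau$ and $\tau'$.

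(iii) For the word $w$ of an entry, there are $\binom me9^e\le(9m)^e$ words $\tau\preceq w$ of order $e$. Thus the sum of $|\ip{\Xi_\tau}{T}|$ over the words of order $e$ is at most $(9m)^e\norm{T}_1$. For $z\ge0$ and $\lambda\ge1$ we have $\log(2+z)\le1+\log\lambda+z/\lambda$. Using this with $\lambda=(18m)^e\Lambda$ for the words of order $e$, we bound the sum in (iii) by
\[
   \sum_{e\ge0}2^{-e}\Bigl(4K^2\bigl(1+\log\Lambda+e\log(18m)\bigr)+\norm{T}_1/\Lambda\Bigr)
   =O\bigl(K^2\log(2m\Lambda)+\norm{T}_1/\Lambda\bigr). \qedhere
\]
\end{proof}

\section{A compression lemma}

The scheme turns the product of one matrix with $r$ vectors into products of many small matrices with one vector each. The small matrices are fixed in advance, so Lemma~\ref{lem:tables} can be applied to each of them. In this way the two savings multiply.

\begin{lemma}\label{lem:block}
Let $r\ge4$ be a power of $4$ with $r^{16}\le d$. Let $T\in\R^{n\times d}$, $X\in\R^{n\times r}$ and $Y\in\R^{d\times r}$.
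\begin{itemize}
\item[(i)] Each of $XY^T$, $TY$ and $T^TX$ can be computed in $O(N\log r)+nr^{O(1)}$ time.
\item[(ii)] Suppose that $T$ is an integer matrix with $\norm{T}_1\le\Lambda N$, where $2\le\Lambda\le N^{O(1)}$. Then $T$ can be preprocessed in $O(N\log(r\Lambda))+n\sqrt d\,r^{O(1)}$ time, after which $TY$ and $T^TX$ can be computed exactly, for any $X$ and $Y$, in time
\[
   O\Bigl(\frac{N\log(\Lambda\log r)}{\log d}\Bigr)+n\sqrt d\,r^{O(1)}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Take the scheme of Lemma~\ref{lem:scheme}. As $K\le d$, we may pad with zeros so that $K$ divides $n$ and $d$, at most doubling each. Cut $X$ and $Y$ into bands $X_I$ and $Y_J$ of $K$ rows, and cut $T$ into $K\times K$ tiles $T_{IJ}$. For $\tau\in\Words$, define two vectors and an $(n/K)\times(d/K)$ matrix by
\[
  x_\tau=(\ip{\Phi_\tau}{X_I})_I,\qquad y_\tau=(\ip{\Psi_\tau}{Y_J})_J,\qquad C_\tau=(\ip{\Xi_\tau}{T_{IJ}})_{I,J}.
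\]
All the vectors can be computed directly in $O(nK^2r)=nr^{O(1)}$ time. All the matrices $C_\tau$ can be computed in $O(N\log r)$ time, by applying Lemma~\ref{lem:scheme}(ii) to each tile. Together they have at most $8N$ entries.

By Lemma~\ref{lem:scheme}(i), tile $(I,J)$ of $XY^T$ is $\sum_\tau(x_\tau)_I(y_\tau)_J\,\Xi_\tau$. The adjoint map computes all these tiles in $O(N\log r)$ time. The same formula shows that, for all $X$ and $Y$,
\[
   \ip{X}{TY}=\ip{T^TX}{Y}=\ip{T}{XY^T}=\sum_\tau x_\tau^TC_\tau y_\tau .
\]
Comparing coefficients, the bands of the other two products are
\begin{equation}\label{eq:bands}
   (TY)_I=\sum_\tau(C_\tau y_\tau)_I\,\Phi_\tau,\qquad
   (T^TX)_J=\sum_\tau(C_\tau^Tx_\tau)_J\,\Psi_\tau .
\end{equation}
Evaluating \eqref{eq:bands} takes one matrix-vector product for each $C_\tau$, and $nr^{O(1)}$ further time. Computing these products directly proves (i).

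For (ii), the $C_\tau$ are integer matrices. Preprocess each of them by Lemma~\ref{lem:tables}, with $s=N/K^2$ and $h=\lceil\frac12\log d\rceil$. Summing Lemma~\ref{lem:scheme}(iii) over the tiles, their parameters $W$ add up to
\[
   O\bigl(N+N\log(\Lambda\log r)+\norm{T}_1/\Lambda\bigr)=O\bigl(N\log(\Lambda\log r)\bigr).
\]
The terms $a+b2^h$ add up to $O(K^2(n/K+d^{3/2}/K))=O(Kn\sqrt d)$. Both time bounds follow.
\end{proof}

The following is our main lemma. It replaces any real matrix by one that is as good for rank $k$ approximation and is much cheaper to apply.

\begin{lemma}\label{lem:compress}
There is a constant $0<c\le1/10$ such that the following holds whenever $k/\eps\le d^c$. Given $A\in\R^{n\times d}$, one can build in $O(N\log(k/\eps))$ time a representation of a matrix $\tA$, such that any block product with $\tA$ can be computed exactly in time
\[
   O\Bigl(\frac{N\log(\eps^{-1}\log 2k)}{\log d}\Bigr).
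\]
With probability at least $0.98$, we have $\norm{A-\tA}_2\le\eps\,\sigma_{k+1}(A)$.
\end{lemma}

\begin{proof}
Let $r$ be the smallest power of $4$ that is at least $2k+3$. Matrices with fewer than $r$ columns are padded with zeros. Since $k/\eps\ge2$, we have $r\le20k\le(k/\eps)^5\le d^{5c}$. Choose $c$ so small that $r^{16}\le d$, and that the terms $nr^{O(1)}$ and $n\sqrt d\,r^{O(1)}$ in Lemma~\ref{lem:block} are $O(nd^{3/4})=O(N/\log d)$.

Compute $U$, $V$, $R$ and $\eta$ as in \eqref{eq:residual}. The three products $A\Omega$, $A^TU$ and $UV^T$ take $O(N\log r)$ time by Lemma~\ref{lem:block}(i), and the orthogonalization takes $O(nr^2)$ time. If $R=0$, let $T=0$. Otherwise, let $T$ be the result of Lemma~\ref{lem:round} for $S=R$ and $s=N$. Here $\Lambda=2+600/\eps$, so this takes $O(N\log(1/\eps))$ time. Put
\[
   \tA=UV^T+\eta T .
\]
By Lemmas~\ref{lem:residual} and~\ref{lem:round}, with probability at least $0.98$,
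\[
   \norm{A-\tA}_2=\norm{R-\eta T}_2\le4\eta\sqrt n\le\eps\sigma .
\]
Finally, preprocess $T$ by Lemma~\ref{lem:block}(ii), in $O(N\log(k/\eps))$ time. A block product with $T$ then has the stated cost. A block product with $UV^T$, kept in factored form, takes $O(nr^2)=O(N/\log d)$ time.
\end{proof}

\section{The algorithm}

\begin{figure}[t]
\centering
\fbox{\begin{minipage}{0.92\linewidth}
\begin{tabbing}
\quad\=\hspace{11.2cm}\=\kill
\textsf{ApproxSpectral}$(A,k,\eps)$\\
\> $\eps_0\leftarrow\eps/4$\\
\> \textbf{if} $k/\eps_0>d^c$ \textbf{then} compute the SVD and \textbf{return} the exact solution\\
\> $\Omega\leftarrow$ a $d\times(2k+3)$ Gaussian matrix\\
\> $U\leftarrow$ an orthonormal basis for $A\Omega$,\quad $V\leftarrow A^TU$,\quad $R\leftarrow A-UV^T$\\
\> $\eta\leftarrow\eps_0\norm{R}_F/(600\sqrt N)$\\
\> $T\leftarrow$ a random rounding of $R/\eta$, or $0$ if $R=0$ \> (Lemma~\ref{lem:round})\\
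\> preprocess $T$ for block products \> (Lemma~\ref{lem:block})\\
\> $Z\leftarrow$ block Krylov iteration on $UV^T+\eta T$, with error $\eps_0$ \> (Theorem~\ref{thm:krylov})\\
\> \textbf{return} $Z$ and $B=Z(Z^TA)$
\end{tabbing}
\end{minipage}}
\caption{Rank $k$ approximation in the spectral norm. The thin products outside the Krylov iteration are computed by Lemma~\ref{lem:block}(i).}
\label{fig:alg}
\end{figure}

Figure~\ref{fig:alg} shows the complete algorithm.

\begin{theorem}\label{thm:main}
Let $A$ be any real $n\times d$ matrix, where $n\ge d>k\ge1$, and let $0<\eps\le1/2$. The algorithm $\textsf{ApproxSpectral}(A,k,\eps)$ computes a matrix $Z$ with orthonormal columns $z_1,\dots,z_k$, and the matrix $B=ZZ^TA$, in time
\[
   O\Bigl(nd\Bigl(\log k+\frac{\log(1/\eps)}{\sqrt\eps}\Bigr)\Bigr)+n\,(k/\eps)^{O(1)} .
\]
With probability at least $0.9$, all of the following hold:
\begin{itemize}
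\item[(i)] $\norm{A-B}_2\le(1+\eps)\,\sigma_{k+1}(A)$.
\item[(ii)] $\bigl|\norm{A^Tz_i}-\sigma_i(A)\bigr|\le\eps\,\sigma_{k+1}(A)$ for $i\in[k]$.
\item[(iii)] $\unorm{A-B}\le(1+4k\sqrt\eps)\,\unorm{A-A_k}$ for every unitarily invariant norm.
\end{itemize}
\end{theorem}

\begin{proof}
If $k/\eps_0>d^c$, the answer is exact and takes $O(nd^2)=n(k/\eps)^{O(1)}$ time. So assume that $k/\eps_0\le d^c$.

We begin with the quality of the output. The matrix $\tA=UV^T+\eta T$ is the one built in Lemma~\ref{lem:compress} for the error $\eps_0$. With probability at least $0.98$, it is within $\eps_0\sigma$ of $A$. Once $\tA$ is fixed, all products with it are exact, and the Krylov iteration uses fresh randomness. Hence, conditionally on $\tA$, the matrix $Z$ is $\eps_0$-good for $\tA$ with probability at least $0.98$. If both events occur, Lemma~\ref{lem:perturb} gives (i)--(iii).

We turn to the running time. Building $\tA$ takes $O(N\log(k/\eps))$ time, and so does forming $B$. The iteration performs $t=O(\eps^{-1/2}\log d)$ block products. By Lemma~\ref{lem:compress}, their total cost is
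\[
   O\bigl(N\eps^{-1/2}\log(\lambda/\eps)\bigr),\qquad\text{where }\lambda=\log2k .
\]
If $\lambda\le1/\eps$, this is $O(N\eps^{-1/2}\log(1/\eps))$. Otherwise, it is $O(N\sqrt\lambda\log\lambda)=O(N\lambda)$. Finally, $kt=O(d^c\log d)$, so the remaining work of the iteration is $O(n(kt)^2+(kt)^3)=O(N)$.
\end{proof}

Running the algorithm with $(\eps/(4k))^2$ in place of $\eps$ gives the following.

\begin{corollary}\label{cor:all}
In $O\bigl(N(k/\eps)\log(k/\eps)\bigr)+n(k/\eps)^{O(1)}$ time one can compute a matrix $B$ of rank at most $k$ such that, with probability at least $0.9$,
\[
   \unorm{A-B}\le(1+\eps)\min_{\operatorname{rank}(C)\le k}\unorm{A-C}
\]
holds simultaneously for all unitarily invariant norms. For fixed $k$ and $\eps$, the running time is $O(N)$.
\end{corollary}

\begin{remark}
For $k=1$, Theorem~\ref{thm:main}(ii) gives a unit vector $z$ with $\norm{A^Tz}\ge(1-\eps)\norm{A}_2$. Thus the spectral norm, and a direction of nearly maximal variance, can be approximated in $O(N)$ time for fixed $\eps$. This is optimal. Any algorithm with multiplicative error must distinguish the zero matrix from a matrix with a single nonzero entry in a random place, and so must read $\Omega(N)$ entries.
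\end{remark}

\section{Sparse matrices}

Suppose now that $A$ is given by a list of its $s\ge1$ nonzero entries. The residual $R$ of \eqref{eq:residual} is usually dense, so we cannot write it down. We cannot round $A$ itself either, since its entries may be arbitrarily large compared with $\eta$. Instead, we subtract $UV^T$ only on $O(ks)$ entries, which form a few rectangles.

To find these entries we use the idea behind the sampling lemma of Har-Peled \cite{Har06}: an ellipsoid determined by a random sample of a low dimensional point set leaves few points outside. We count these outliers as in Cohen \textit{et al.}\ \cite{CLM15}.

\begin{lemma}\label{lem:split}
Let $U\in\R^{n\times r}$ have orthonormal columns, $V=A^TU$ and $R=A-UV^T$. In expected time $O(sr^2+nr^2\log^2n)$ one can find, with probability at least $0.99$, a decomposition $A=F+S$ such that:
\begin{itemize}
\item[(i)] $F$ and $F^T$ can be applied to a vector in $O(nr\log^2n)$ time.
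\item[(ii)] $S$ is given explicitly, has at most $65rs$ nonzero entries, and $\norm{S}_F^2\le5\norm{R}_F^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u_i$ and $v_j$ be the rows of $U$ and $V$. A set $G\subseteq[n]$ \emph{covers} $i$ if
\[
   \ip{u_i}{v}^2\le\sum_{l\in G}\ip{u_l}{v}^2\qquad\text{for all }v\in\R^r .
\]
Equivalently, $u_i$ lies in the ellipsoid $\{\sum_{l\in G}\alpha_lu_l:\norm{\alpha}\le1\}$. Let $\Out(G)$ be the set of indices that are not covered. It can be computed in $O(nr^2)$ time from the SVD of the submatrix $U_G$ with rows in $G$.

Let $G$ contain each index independently with probability $p$. We claim that
\begin{equation}\label{eq:outliers}
   \mathbf{E}\,|\Out(G)|\le2r/p .
\end{equation}
Suppose that $i\in G$ is not covered by $G\setminus\{i\}$. Then some vector in the column space of $U_G$ has more than half of its squared length in coordinate $i$. So the $i$th diagonal entry of the projection onto that space exceeds $1/2$. The trace of the projection is at most $r$, and hence there are at most $2r$ such indices. Let $\pi_i$ be the probability that $G\setminus\{i\}$ does not cover $i$. This event is independent of whether $i\in G$, so $p\sum_i\pi_i\le2r$. As $\Pr[i\in\Out(G)]\le\pi_i$, the claim follows.

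For each \emph{scale} $t\in\{1,2,4,\dots\}$ with $t<2n$, draw $O(\log n)$ independent samples with $p=1/(4t)$, and compute their outliers. Consider a nonzero column $A_j$ with $s_j$ nonzero entries, and let $t$ be the scale with $s_j\le t<2s_j$. Write $R_j$ for column $j$ of $R$. A sample $G$ of this scale \emph{serves} $j$ if
\[
   |\Out(G)|\le32rt\qquad\text{and}\qquad\sum_{i\notin\Out(G)}A_{ij}^2\le4\norm{R_j}^2 .
\]
We show that this has probability at least $1/4$. By \eqref{eq:outliers} and Markov's inequality, each of the following three events has probability at most $1/4$:
\[
  |\Out(G)|>32rt,\qquad
  G\text{ meets the support of }A_j,\qquad
  \sum_{l\in G}R_{lj}^2>\norm{R_j}^2/t .
\]
Suppose that none of them occurs. Then $\ip{u_l}{v_j}=-R_{lj}$ for all $l\in G$. Therefore $\ip{u_i}{v_j}^2\le\norm{R_j}^2/t$ for every covered $i$. Summing $A_{ij}^2\le2R_{ij}^2+2\ip{u_i}{v_j}^2$ over the at most $t$ covered indices in the support of $A_j$ shows that $G$ serves $j$.

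It follows that, with probability at least $0.99$, every nonzero column $j$ is served by some sample. Let $G_j$ be the first such sample. Since $\norm{R_j}^2=\norm{A_j}^2-\norm{v_j}^2$, all these norms can be computed in $O(sr+dr)$ time. Testing a sample then takes $O(s_j)$ time, and the expected number of tests for column $j$ is at most $4$.

Set $F_{ij}=\ip{u_i}{v_j}$ if $A_j\ne0$ and $i\in\Out(G_j)$, and $F_{ij}=0$ otherwise. Grouping the columns by their sample writes $F$ as a sum of $O(\log^2n)$ submatrices of $UV^T$, padded with zeros. Each of them can be applied in $O(nr)$ time, which proves (i). For $A_j\ne0$, column $j$ of $S=A-F$ agrees with $R_j$ on $\Out(G_j)$, and with $A_j$ elsewhere. It has at most $64rs_j+s_j$ nonzero entries, each computable in $O(r)$ time, and its squared length is at most $5\norm{R_j}^2$. The other columns of $S$ are zero. This proves (ii).
\end{proof}

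\begin{theorem}\label{thm:sparse}
Let $A$ have $s\ge1$ nonzero entries. One can compute $Z$ and $Z^TA$, satisfying (i)--(iii) of Theorem~\ref{thm:main} with probability at least $0.9$, in expected time
\[
   O\Bigl(\frac{s\,k^2}{\sqrt\eps}\log\frac{N}{s\eps}\Bigr)+n\,(k\eps^{-1}\log n)^{O(1)} .
\]
\end{theorem}

\begin{proof}
Let $\eps_0=\eps/4$. As before, we may assume that $k/\eps_0\le d^c$. If $s<d^{3/2}$, then $\log(N/s)\ge\frac12\log d$, and applying Theorem~\ref{thm:krylov} to $A$ itself is fast enough. So assume that $s\ge d^{3/2}$.

Compute $U$, $V$ and $\eta$ of \eqref{eq:residual}, for the error $\eps_0$, in $O(sk+nk^2)$ time. Here we use $\norm{R}_F^2=\norm{A}_F^2-\norm{V}_F^2$. If $R=0$, we run the iteration on $UV^T$. Otherwise, write $A=F+S$ by Lemma~\ref{lem:split}, where $r\le2k+3$ is the number of columns of $U$, and give up if this fails. Round $S$ by Lemma~\ref{lem:round}, with $s'=\min(65rs,N)$ as the bound on the number of entries, and put $\tA=F+\eta T$. With probability at least $0.97$, all these steps succeed and
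\[
   \norm{A-\tA}_2=\norm{S-\eta T}_2\le4\eta\sqrt n\le\eps_0\sigma .
\]

Since $\norm{S}_F\le\sqrt5\norm{R}_F$ and $s'\ge s$, the rounding has $\Lambda=O(\eps^{-1}\sqrt{N/s})$. By concavity, the parameter of $T$ in Lemma~\ref{lem:tables} satisfies
\[
   W\le s'\log(2N/s')+s'\log(2+\Lambda)=O\Bigl(ks\log\frac{N}{s\eps}\Bigr).
\]
The same bound holds for the time spent on rounding. Bucket sort the entries of $T$, and preprocess it with $h=\lceil\frac14\log d\rceil$. Then $\tA$ or $\tA^T$ can be applied to a vector in $O(W/\log d+d^{5/4}+nk\log^2n)$ time, and $d^{5/4}=O(s/\log d)$. Theorem~\ref{thm:krylov} needs $O(k\eps^{-1/2}\log d)$ such products, which gives the stated running time. Lemma~\ref{lem:perturb} gives the guarantees.
\end{proof}

\section{Conclusions}

We showed that, for fixed $k$ and $\eps$, the guarantee of the truncated SVD can be matched up to a factor $1+\eps$ in linear time, in all unitarily invariant norms at once. The factor $\log d$ is necessary in the number of matrix-vector products, but it is not necessary in the number of operations.

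Two gaps remain between our bounds and the time $O(\nnz(A))+n(k/\eps)^{O(1)}$ known for the Frobenius norm. The first is the factor $\log(2N/s)$ for sparse matrices. Up to a constant, it is the number of bits per entry needed to describe the positions of the nonzero entries, so removing it seems to require a different idea. The second is the dependence of the leading term on $k$ and $\eps$.

The constant $c$ in Lemma~\ref{lem:compress} is small, so the logarithmic dependence on $k$ is of theoretical interest only. The simpler algorithm of Remark~\ref{rem:easy} does not use the bilinear scheme. Our analysis assumes exact arithmetic, and it would be interesting to study that algorithm in finite precision.

\end{document}
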